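\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbf R}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bF}{\mathbf F}
\newcommand{\HH}{\mathcal H^2}
\newcommand{\deH}{\partial\mathcal H^2}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\PSp}{\operatorname{PSp}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Fl}{\mathcal F}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\g}{\gamma}

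\begin{document}

\title[Crossing free currents and maximal representations]{Crossing free currents, tropical configurations and degenerations of maximal representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Burger, Iozzi, Parreau and Pozzetti attach a geodesic current to every maximal framed representation of a surface group into $\PSp(2n,\bF)$, with $\bF$ real closed. We determine which currents occur over non-Archimedean fields: they are exactly those whose support does not contain $n+1$ pairwise crossing geodesics. For a closed surface this identifies, in every rank, the boundary of the space of maximal representations among projective currents, and shows that the Hitchin component already reaches all of it. The representations are built from a solution of the tropical Pl\"ucker relations given by an optimization problem on chord diagrams.
\end{abstract}
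\maketitle

\section{Introduction}

\subsection*{The currents of maximal framed representations}
Fix a hyperbolic surface $\Sigma=\Gamma\backslash\HH$ of finite area, with $\Gamma<\PSL(2,\bR)$ torsion-free, and write $H_\Gamma\subset\deH$ for the set of endpoints of axes of hyperbolic elements. Let $\bF$ be a real closed field with an order compatible valuation $v\colon\bF^\times\to\bR$. We consider two cases: either $\bF=\bR$ and $v=-\ln|\cdot|$, or $v$ is non-Archimedean. One calls $\rho\colon\Gamma\to\PSp(2n,\bF)$ \emph{maximal framed} if some equivariant map from $H_\Gamma$ to the Lagrangians of $\bF^{2n}$ takes positively oriented triples to triples of Maslov index $n$. Real maximal representations have this property \cite{BIW}, and so do the ultralimits that describe their degenerations \cite{BP}.

A \emph{geodesic current} is a Radon measure on the space $(\deH)^{(2)}$ of geodesics which is invariant under $\Gamma$ and under the flip. The main theorem of Burger, Iozzi, Parreau and Pozzetti in \cite[Theorem~1.2]{BIPP}, which extends work of Martone and Zhang over $\bR$ \cite{MZ}, attaches to a maximal framed $\rho$ a current $\mu_\rho$ such that
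\begin{equation}\label{e.length}
i(\mu_\rho,\delta_c)=L(\rho(\g)):=-2\sum_{k=1}^n v(|\lambda_k|)
\end{equation}
whenever $\g$ represents the closed geodesic $c$. Here $\lambda_1,\dots,\lambda_n$ are the $n$ eigenvalues of $\rho(\g)$ of largest modulus. They also show that $\mu_\rho$ is a measured lamination if $n=1$ and $v$ is non-Archimedean. Our purpose is to turn their theorem into a characterization, valid for all $n$.

\begin{defn}
Two geodesics \emph{cross} if they meet transversely. A current is \emph{$k$-crossing free} if its support does not contain $k$ pairwise crossing geodesics.
\end{defn}

The terminology is that of \cite{PS}. The $2$-crossing free currents are the measured laminations.

\begin{thm}\label{t.main}
Let $n\geq1$. For a geodesic current $\mu$ on $\Sigma$ the following are equivalent.
\begin{enumerate}
\item The current $\mu$ is $(n+1)$-crossing free.
\item There are a real closed field $\bF$ with a non-Archimedean order compatible valuation and a maximal framed $\rho\colon\Gamma\to\PSp(2n,\bF)$ with $\mu_\rho=\mu$.
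\item There are maximal framed $\rho_j\colon\Gamma\to\PSp(2n,\bR)$ and $T_j\to\infty$ such that $\mu_{\rho_j}/T_j\to\mu$ in the weak-$*$ topology.
\end{enumerate}
In (2) one Robinson field serves for all $\mu$. If $\Sigma$ is compact, the $\rho_j$ in (3) can be chosen Hitchin.
\end{thm}

We make no assumption on the atoms of $\mu$, and its support may enter the cusps. For compact $\Sigma$, let $\partial\mathrm{Max}_n$ be the set of projective currents $\lim[\mu_{\rho_j}]$, where $(\rho_j)$ is a sequence of maximal representations into $\PSp(2n,\bR)$ leaving every compact subset of the character variety. Define $\partial\mathrm{Hit}_n$ in the same way, using only Hitchin representations into $\PSp(2n,\bR)$.

\begin{cor}\label{c.boundary}
If $\Sigma$ is compact, then
\[
\partial\mathrm{Max}_n=\partial\mathrm{Hit}_n=\{[\mu]:\ \mu\neq0\text{ is $(n+1)$-crossing free}\}.
\]
These sets increase strictly with $n$. Their union contains every weighted multicurve, simple or not, and is dense in the space of projective currents.
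\end{cor}

For $n=1$ this is Thurston's description of the boundary of Teichm\"uller space, in the form given by Bonahon \cite{Bo}. The closest result in higher rank is due to Reid \cite[Theorem~1]{Re}. He considers the oriented currents attached to the spectral radius of Hitchin representations into $\mathrm{SL}(d,\bR)$, and shows that a boundary current has no $d$ coherently oriented, pairwise crossing geodesics in its support. He asks whether his tropical rank conditions characterize the boundary currents, and which multicurves occur. Theorem~\ref{t.main} settles the corresponding realization problem for $\PSp(2n,\bR)$ and the length $L$; it does not address his questions for $\mathrm{SL}(d,\bR)$, nor the finer Weyl chamber valued length. Boundaries have been described for $\PSL(2,\bR)\times\PSL(2,\bR)$ in \cite{BIPP2}, and, for a different length function, for the $\mathrm{SO}_0(2,3)$-Hitchin component in \cite{OT}. We know of no earlier determination of $\partial\mathrm{Max}_n$ for any $n\geq2$.

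The necessity of (1) comes from an estimate that is also of interest over $\bR$.

\begin{thm}\label{t.bound}
Let $\rho\colon\Gamma\to\PSp(2n,\bF)$ be maximal framed, and let $J_1,\dots,J_{2n+2}$ be pairwise disjoint closed arcs of $\deH$, in cyclic order. Then
\[
\min_{1\leq i\leq n+1}\mu_\rho(J_i\times J_{i+n+1})\leq-2n\,v(2n+2).
\]
The right hand side is $2n\ln(2n+2)$ over $\bR$, and $0$ if $v$ is non-Archimedean.
\end{thm}

\subsection*{Tropical configurations}
Most of the paper is devoted to the sufficiency of (1). A current prescribes only the growth of the determinants of pairs of Lagrangians. We complete this to a prescription for all Pl\"ucker coordinates of a configuration of full flags, because such data can be glued without cancellation. We call it a \emph{tropical configuration}, and say that it is \emph{realizable} if each of its finite parts comes from positive tuples of symplectic flags (see \S\ref{s.trop}).

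\begin{thm}\label{t.config}
For every $(n+1)$-crossing free current $\mu$ there is a realizable, $\Gamma$-invariant, left continuous tropical configuration on $\deH$ whose Lagrangian crossratio on the arcs $[d,a]$, $[b,c]$ is $\mu([d,a)\times[b,c))$, for all positively oriented $(a,b,c,d)$.
\end{thm}

\begin{thm}\label{t.lift}
Let $p$ be a realizable, $\Gamma$-invariant, left continuous tropical configuration on $\deH$. Then there are representations $\rho_T\colon\Gamma\to\PSp(2n,\bR)$, $T>0$, and positive $\rho_T$-equivariant maps $F_T$ from $\deH$ to the symplectic flags, which realize $p$ on a dense $\Gamma$-invariant set.
\end{thm}

The framework is that of Fock and Goncharov \cite{FG}; positive tropical points are studied further in \cite{Le,SW}. The gluing scheme behind Theorem~\ref{t.lift} follows \cite{FG,BD} (see also \cite{FTWZ}), and what we add is control of the tropical limit near a closed leaf. The formula behind Theorem~\ref{t.config} is a version with several endpoints of Greene's invariants of a poset \cite{Gr}. It was suggested by the relations of matchings without $(n+1)$-crossings to oscillating tableaux \cite{CDDSY,PRW} and to tropical Pfaffians \cite{CS}, although we use no result of these papers.

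\subsection*{Structure of the paper}
Tropical configurations are introduced in \S\ref{s.flags}. In \S\ref{s.chords} we attach one to a finite chord diagram; the key use of the crossing condition is Lemma~\ref{l.shift}. Theorems~\ref{t.config} and~\ref{t.lift} are proved in \S\ref{s.current} and \S\ref{s.equiv}. In \S\ref{s.appl} we prove Theorems~\ref{t.bound} and~\ref{t.main} and the first part of Corollary~\ref{c.boundary}. The examples in \S\ref{s.examples} give the rest of the corollary.

\section{Positive flags and tropical configurations}\label{s.flags}

After recalling total positivity, we define tropical configurations and establish two tools: a gluing lemma and an estimate for moving one point. Throughout, $N=2n$, and $[a,b]$, $[a,b)$, $(a,b)$ denote positively oriented arcs of the circle. Multisets are written multiplicatively, and $I(x)$ is the multiplicity of $x$ in $I$.

\subsection{Positive tuples of flags}
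Let $E_\infty$ and $E_0$ be the complete flags of $\bR^N$ given by the ordered bases $(e_1,\dots,e_N)$ and $(e_N,\dots,e_1)$. Let $U_{>0}$ be the set of unipotent upper triangular matrices all of whose minors are positive, apart from those that vanish on every upper triangular matrix. A tuple of at least three flags is \emph{totally positive} if an element of $\GL(N,\bR)$ carries it to
\begin{equation}\label{e.normal}
(E_\infty,E_0,u_1E_0,u_1u_2E_0,\dots),\qquad u_i\in U_{>0}.
\end{equation}
If the tuple begins with $E_\infty,E_0$, this element can be taken diagonal with entries $\pm1$.

Given flags $F(x)$ with adapted bases and a multiset $I$ of $N$ indices, let $\Delta(I)$ be the absolute value of the determinant formed by the first $I(x)$ basis vectors of each $F(x)$. We use the following standard facts; see \cite{Lu} and \cite[\S\S5--10]{FG}.
\begin{itemize}
\item[(P1)] Total positivity is preserved by dihedral permutations and by passing to subtuples. Flags at the vertices of a triangulated polygon with at least four vertices form a totally positive tuple if this holds for each quadrilateral made of two adjacent triangles.
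\item[(P2)] If $u\in\overline{U_{>0}}$, then $uU_{>0}$ and $U_{>0}u$ are contained in $U_{>0}$. If moreover $uE_0$ is transverse to $E_0$, then $u\in U_{>0}$.
\item[(P3)] For a totally positive tuple all $\Delta(I)$ are nonzero. For distinct indices $a,b,c,d$ in cyclic order and any multiset $S$ of size $N-2$,
\[
\Delta(Sac)\Delta(Sbd)=\Delta(Sab)\Delta(Scd)+\Delta(Sad)\Delta(Sbc).
\]
\end{itemize}

We take the symplectic form $\langle e_i,e_{N+1-j}\rangle=\pm(-1)^i\delta_{ij}$. Let $\Fl$ be the space of \emph{symplectic flags}, those with $F^{N-k}=(F^k)^\perp$, and put $U^+=U_{>0}\cap\Sp(2n,\bR)$. This set contains the exponential of the standard nilpotent Jordan block.

For $u\in U^+$ write $(uE_0)^n$ as the graph of $Z\colon E_0^n\to E_\infty^n$. The $k$-th leading principal minor of the symmetric matrix $((-1)^iZ_{i,N+1-j})_{i,j\leq n}$ is $(-1)^{kn}$ times the minor of $u$ on the last $n$ columns and the rows $1,\dots,k,n+1,\dots,N-k$. By Sylvester's criterion we can therefore fix the sign of the form so that $(E_\infty^n,E_0^n,(uE_0)^n)$ is maximal for all $u\in U^+$.

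We call a tuple in $\Fl$ \emph{positive} if $\Sp(2n,\bR)$ carries it to the form \eqref{e.normal} with $u_i\in U^+$. A map from a subset of the circle to $\Fl$ is positive if it sends positively oriented tuples to positive tuples.

A totally positive tuple in $\Fl$ is either positive or the image of a positive tuple under an antisymplectic map. Indeed, move its first two flags to $E_\infty,E_0$ by $\Sp(2n,\bR)$, and let $d$ be the diagonal sign matrix giving \eqref{e.normal}. The matrices $du_id^{-1}$ are symplectic, so their superdiagonals are palindromic. This forces $d_kd_{N+1-k}$ to be independent of $k$, so $d$ is symplectic or antisymplectic and $u_i\in U^+$. Any one triple of Lagrangians distinguishes the two cases. Hence (P1) also holds for positive tuples, with cyclic permutations in place of dihedral ones.

\subsection{Tropical configurations}\label{s.trop}
Let $Y$ be a subset of the circle with at least three points, and $M(Y)$ the set of multisets of size $N$ in $Y$.

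\begin{defn}
A \emph{tropical configuration} on $Y$ is a function $p\colon M(Y)\to\bR$ such that
\begin{itemize}
\item[(T1)] $p(x^N)=0$ and $p(x^ky^{N-k})=p(x^{N-k}y^k)$;
\item[(T2)] for all positively oriented $(a,b,c,d)$ and all $S$ of size $N-2$,
\[
p(Sac)+p(Sbd)=\max\{p(Sab)+p(Scd),\ p(Sad)+p(Sbc)\}.
\]
\end{itemize}
\end{defn}

A \emph{gauge} is a function $G(I)=\sum_xg_x(I(x))$ with $g_x(0)=0$ and $g_x(k)=g_x(N-k)$. It determines the $g_x$, since for distinct $x,y,z$
\begin{equation}\label{e.gauge}
2g_x(k)=G(x^ky^{N-k})+G(x^kz^{N-k})-G(y^kz^{N-k}).
\end{equation}
Adding a gauge preserves (T1) and (T2).

For a positively oriented tuple $\bx=(x_1,\dots,x_m)$, $m\geq3$, let $p[\bx]$ be the restriction of $p$, viewed in the finite dimensional space of functions on $M(\{1,\dots,m\})$ modulo gauges. We give this space the quotient of the supremum norm. A compatible family of such classes always comes from a function on $M(Y)$: fix $o,o',o''\in Y$ and take the unique representatives that vanish on all $x^ko^{N-k}$ and on all $o'^{\,k}o''^{\,N-k}$.

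A configuration on $\deH$ is \emph{$\Gamma$-invariant} if $p[\g\bx]=p[\bx]$ for all $\g\in\Gamma$. It is \emph{left continuous} if $p[\by]\to p[\bx]$ whenever each $y_i$ equals $x_i$ or tends to it from the left.

A \emph{decoration} of $F\in\Fl$ is the basis of columns of some $g\in\Sp(2n,\bR)$ with $gE_\infty=F$. For a positive map $Y\to\Fl$ with decorations, $\ln\Delta$ satisfies (T1), and by (P3) it satisfies the inequality $\geq$ in (T2). Changing the decorations adds an arbitrary gauge.

\begin{defn}
A family of positive maps $F_T\colon Y\to\Fl$, $T>0$, \emph{realizes} $p$ if $P_T:=T^{-1}\ln\Delta_{F_T}$ satisfies $P_T[\bx]\to p[\bx]$ as $T\to\infty$, for all $\bx$. We call $p$ \emph{realizable} if its restriction to each finite set is realized by some family.
\end{defn}

On a finite set, realizing $p$ means that $P_T\to p$ for suitable decorations. Realizability is preserved by multiplication by positive constants (reparametrize $T$) and by limits modulo gauges (use a diagonal argument).

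\subsection{Gluing}
\begin{lem}\label{l.glue}
Let $p$ be a tropical configuration on $Y=Y'\cup Y''$, where $\{x,z',y\}\subset Y'\subset[x,y]$, $\{y,z'',x\}\subset Y''\subset[y,x]$, and $x,z',y,z''$ are distinct.
\begin{enumerate}
\item If the restrictions of maps $F_T\colon Y\to\Fl$ to $Y'$, to $Y''$ and to $\{x,z',y,z''\}$ realize $p$, then $F_T$ realizes $p$.
\item If $F'_T$ and $F''_T$ realize $p$ on $Y'$ and $Y''$, there are $g_T\in\Sp(2n,\bR)$ such that $F'_T$ and $g_TF''_T$ agree at $x,y$ and together realize $p$. One may replace $g_T$ by $s_Tg_T$, for any symplectic $s_T$ that fixes $F_T'(x)$ and $F_T'(y)$ and has positive eigenvalues $e^{o(T)}$.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with a claim. Suppose that $Y$ is the vertex set of a triangulated polygon, that the $F_T$ are positive and decorated, and that $P_T(I)\to p(I)$ whenever $I$ is supported on a triangle of the triangulation. Then this holds for all $I$.

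By (P3) and (T2), convergence at $Sac,Sab,Scd,Sad,Sbc$ implies convergence at $Sbd$. On a quadrilateral $(a,b,c,d)$ with diagonal $ac$, induction on $I(b)+I(d)$ thus gives convergence for all $I$ supported on it. So the hypothesis survives flips, and we may assume that $Y=\{a,y_1,\dots,y_m\}$ with triangles $(a,y_i,y_{i+1})$. Let $b=y_i$ and $d=y_j$ be the first and last elements of $I$ other than $a$. If $j-i\geq2$, apply the relation with $c=y_{i+1}$. Each of the five other multisets is smaller in the lexicographic order given by the number of elements other than $a$, then $j-i$, then $I(y_i)+I(y_j)$. The claim follows.

(1) We may assume $Y$ finite. Take a triangulation containing $(x,z',y)$ and $(y,z'',x)$. Positivity follows from (P1). Choose decorations giving convergence on each of the three sets. By \eqref{e.gauge}, on a common triple two such choices differ by a gauge with all $g_w=o(T)$. So one choice gives convergence on both $Y'$ and $Y''$, and the claim applies.

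(2) Decorate the two triples so that convergence holds on each. After changing one decoration by an $o(T)$ gauge, the numbers $\Delta(x^ky^{N-k})$ are the same for both. Move the flags at $x,y$ to $E_\infty,E_0$ in such a way that those at $z',z''$ become $u'^{-1}E_0$ and $u''E_0$, with $u',u''\in U^+$. A positive diagonal symplectic matrix then matches the decorations at $x$, and hence at $y$, up to signs and unipotent factors, which do not affect $\Delta$. The resulting quadruple is positive and realizes $p$ by the claim. Now apply (1). The factor $s_T$ preserves positivity and changes the decorations at $x,y$ by $o(T)$ gauges only.
\end{proof}

\subsection{Crossratios}
Let $p$ satisfy (T1) and the inequality $\geq$ in (T2). For disjoint arcs $J=[x,x']$ and $K=[z,z']$ with endpoints in $Y$ put
\[
b^p_k(J,K)=p(x^kz^{N-k})+p(x'^{\,k}z'^{\,N-k})-p(x'^{\,k}z^{N-k})-p(x^kz'^{\,N-k}),
\]
and $\beta_p=\sum_{k=1}^{N-1}b^p_k$. These numbers are unchanged by gauges, symmetric in $J,K$, and additive under subdivision of either arc. We call $b_n^p$ the \emph{Lagrangian crossratio}.

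\begin{lem}\label{l.move}
We have $b_k^p\geq0$. If $\bx$ and $\bx'$ differ in one entry, which lies in $J$ for both, and all other entries lie in $K$, then
\[
\|p[\bx]-p[\bx']\|\leq\beta_p(J,K).
\]
\end{lem}

\begin{proof}
Put $D_k(S)=p(x^kS)-p(x'^{\,k}S)$ for multisets $S$ of size $N-k$ in $K$. If $c$ precedes $d$ in $K$, then
\[
p(S'xc)-p(S'x'c)\geq p(S'xd)-p(S'x'd)
\]
for every $S'$. Summing $k$ such inequalities, we see that $D_k$ is nonincreasing in each element of $S$. Hence $D_k(S)$ lies between $D_k(z'^{\,N-k})$ and $D_k(z^{N-k})$, whose difference is $b_k^p(J,K)\geq0$. By additivity we may now assume that the two differing entries are $x$ and $x'$. By (T1) the function $k\mapsto D_k(z^{N-k})$ defines a gauge, and subtracting it gives the estimate.
\end{proof}

\section{The tropical configuration of a chord diagram}\label{s.chords}

A \emph{diagram} $D$ is a finite set of chords of the circle $\bR/\bZ$ with positive weights $w$. Chords may share an endpoint, in which case they do not cross. The points of all multisets in this section avoid the endpoints of chords. A \emph{chain} from $x$ to $y$ is a set of pairwise non-crossing chords of $D$, each of which separates $x$ from $y$. For a multiset $I$ of even size $2k$ define
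\[
p_D(I)=\max\ w(C_1\cup\dots\cup C_k).
\]
The maximum is over all ways of splitting $I$ into pairs $x_iy_i$ and all chains $C_i$ from $x_i$ to $y_i$. The aim of the section is the following result.

\begin{prop}\label{p.diagram}
If $D$ has no $n+1$ pairwise crossing chords, then $p_D$, restricted to multisets of size $N$, is a realizable tropical configuration. Moreover $p_D(x^ny^n)$ is the total weight of the chords separating $x$ from $y$.
\end{prop}

We write $p=p_D$. The number $p(x^ky^{N-k})$ is the largest weight of a union of $\min(k,N-k)$ chains from $x$ to $y$, which gives (T1). The chords separating $x$ from $y$ are partially ordered by nesting, and the antichains are the pairwise crossing families. Dilworth's theorem thus gives the last assertion. We prove (T2) in \S\S\ref{s.exch}--\ref{s.pluecker} and realizability in \S\ref{s.real}.

\subsection{An exchange inequality}\label{s.exch}
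\begin{lem}\label{l.exchange}
For any diagram, any $S$ of even size and distinct $a,b,c,d$,
\[
p(Sac)+p(Sbd)\leq\max\{p(Sab)+p(Scd),\ p(Sad)+p(Sbc),\ p(S)+p(Sabcd)\}.
\]
\end{lem}

\begin{proof}
Each chord has two \emph{sides}, which are open arcs. Form a graph whose vertices are the sides and the elements of $I$, with copies distinguished. Join any two elements of $I$, and any two vertices that are disjoint subsets of the circle. The weight of a perfect matching is the total weight of the chords whose two sides are \emph{not} matched with each other.

Then $p(I)$ is the largest weight of a perfect matching. Indeed, the chains in the definition can be made disjoint. If the sides containing $x$ of a chain from $x$ to $y$ are $A_1\subset\dots\subset A_r$, with opposite sides $A_i^*$, use the edges $xA_1^*,A_1A_2^*,\dots,A_ry$. Conversely, given a matching, follow alternately its edges and the map $A\mapsto A^*$. Along the chords that count, this produces strictly increasing arcs. So there are no cycles, and these chords form chains between paired elements of $I$.

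Superpose optimal matchings for $Sac$ and $Sbd$. The component of $a$ is an alternating path ending at $b$, $c$ or $d$. Exchanging the two matchings along it preserves the total weight, and yields matchings for $(Sbc,Sad)$, $(S,Sabcd)$ or $(Scd,Sab)$ respectively.
\end{proof}

\subsection{Height functions}
Give the strip $\Omega=\{(s,t)\in\bR^2:s\leq t\leq s+1\}$ the product order, and let $\iota(s,t)=(t,s+1)$. The lifts of a chord form an $\iota$-orbit in $\Omega$. Let $\epsilon>0$ be less than half the distance between any two distinct points among the endpoints of chords and the finitely many points under consideration. For a lifted chord $e=(s,t)$ put $e^\pm=(s\pm\epsilon,t\pm\epsilon)$. Thus $e^+\leq e'^-$ exactly when $s<s'$ and $t<t'$; we then write $e\prec e'$.

A \emph{height function} is an order preserving map $h\colon\Omega\to\bZ$ such that $h\circ\iota^2-h$ is constant. Its \emph{value} is
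\[
\Phi(h)=\sum_{e\bmod\iota^2}w(e)\min\{1,h(e^+)-h(e^-)\}.
\]
A \emph{counting function} of $I$ is a right continuous step function $f\colon\bR\to\bZ$ whose jump at each point is the multiplicity of its image in $I$. For $|I|=2k$ we say that $h$ \emph{belongs to} $I$ if $h\circ\iota=h+k$ and $s\mapsto h(s,s)$ is a counting function of $I$.

\begin{lem}\label{l.height}
The largest value of a height function belonging to $I$ is $2p(I)$.
\end{lem}

\begin{proof}
If $I$ is empty, $h$ is constant. Otherwise let $h$ belong to $I$, and put
\[
x_j=\min\{s:h(s,s)\geq j\},\qquad C_j=\{e:h(e^-)<j\leq h(e^+)\}.
\]
If $(s,t)\in C_j$, monotonicity gives $s<x_j<t$. Since $\iota C_j=C_{j+k}$, also $t<x_{j+k}<s+1$. No two elements of $C_j$ are related by $\prec$, so $C_j$ projects to a chain from $x_j$ to $x_{j+k}$. The chains $C_1,\dots,C_k$ cover all chords that contribute to $\Phi(h)$. Hence $\Phi(h)\leq2p(I)$.

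Conversely, consider a chain from $x$ to $y$, with lifts $x\leq y<x+1$. Lift its chords to points $e=(s,t)$ with $s<x<t<y<s+1$. Let $V\subset\Omega$ be the upper set generated by $(x,x)$, $(y-1,y)$ and the points $e^+$. It contains none of the $e^-$, because the chords do not cross. It contains $(s,s)$ if and only if $s\geq x$, and $(s,s+1)$ if and only if $s+1\geq y$. Therefore
\[
\sum_{j>0}1_{\iota^jV}+\sum_{j\leq0}(1_{\iota^jV}-1)
\]
belongs to $xy$ and increases strictly across every lift of a chord of the chain. Add these functions over an optimal system of chains for $I$.
\end{proof}

The next lemma is a standard device in discrete convex analysis \cite{Mu}.

\begin{lem}\label{l.mix}
Let $h,h'$ be height functions, and let $\psi\colon\bZ\to\bZ$ satisfy $\psi(m+1)-\psi(m)\in\{0,1\}$. Put $h_1=h+\psi(h'-h)$ and $h_2=h'-\psi(h'-h)$. If $h_1\circ\iota^2-h_1$ is constant, then $h_1,h_2$ are height functions and $\Phi(h_1)+\Phi(h_2)\geq\Phi(h)+\Phi(h')$.
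\end{lem}

\begin{proof}
Between any two points, the increments of $h_1$ and $h_2$ lie between those of $h$ and $h'$ and have the same sum. The function $\min\{1,\cdot\}$ is concave.
\end{proof}

\subsection{The Pl\"ucker relations}\label{s.pluecker}
From now on $D$ has no $n+1$ pairwise crossing chords. This lets us lower a height function on one edge of $\Omega$ at no cost.

\begin{lem}\label{l.shift}
Let $h$ belong to a multiset of size $2n+2$, and put $f(s)=h(s,s)$, so that $h(s,s+1)=f(s)+n+1$. There is a height function $\tilde h$ with
\[
\tilde h(s,s)=f(s),\qquad\tilde h(s,s+1)=f(s)+n,\qquad\Phi(\tilde h)\geq\Phi(h).
\]
\end{lem}

\begin{proof}
Let $Z$ be the $\iota$-invariant set of lifted chords with $h(e^+)>h(e^-)$, and let $h_0$ be the function on $\partial\Omega$ with the required values. Define $\tilde h(z)$ as the maximum of $h_0(z_0)+r$ over all $z_0\in\partial\Omega$ and all sequences $e_1\prec\dots\prec e_r$ in $Z$ with $z_0\leq e_1^-$ and $e_r^+\leq z$. For $r=0$ the condition is $z_0\leq z$.

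Then $\tilde h\leq h$. It is a height function, it increases strictly across every $e\in Z$, and $\tilde h\geq h_0$ on $\partial\Omega$. It remains to show that $h_0(z_0)+r\leq f(s)+n$ when $z=(s,s+1)$.

If $z_0=(s_0,s_0+1)$, this follows from $h(z_0)+r\leq h(z)$. Let $z_0=(s_0,s_0)$. Since $s_0\leq s$, we may assume $r>n$. Write $e_i=(s_i,t_i)$. For $1\leq i\leq r-n$ we have
\[
t_i\leq s_{i+n}\qquad\text{or}\qquad s_i+1\leq t_{i+n},
\]
for otherwise $s_i<\dots<s_{i+n}<t_i<\dots<t_{i+n}<s_i+1$, and the chords $e_i,\dots,e_{i+n}$ cross pairwise. Let $i$ be the last index for which the first alternative holds, or $i=0$ if there is none. As $\iota^{-1}e_j=(t_j-1,s_j)$, the first alternative at $i$ and the second at $i+1$ give
\[
e_1\prec\dots\prec e_i\prec\iota^{-1}e_{i+n+1}\prec\dots\prec\iota^{-1}e_r.
\]
These are $r-n$ elements of $Z$. All their coordinates lie in $[s_1,s_r]$, also in the extreme cases $i=0$ and $i=r-n$. Since $s_0\leq s_1-\epsilon$ and $s_r+\epsilon\leq s$, we get $r-n\leq h(s,s)-h(s_0,s_0)=f(s)-f(s_0)$.
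\end{proof}

\begin{proof}[Proof of (T2)]
Take optimal height functions $h,h'$ belonging to $Sab$ and $Scd$, or to $Sad$ and $Sbc$. The functions $\lfloor(h+h')/2\rfloor$ and $\lceil(h+h')/2\rceil$ belong to $Sac$ and $Sbd$, in some order. Lemma~\ref{l.mix} with $\psi(m)=\lfloor m/2\rfloor$ gives the inequality $\geq$ in (T2).

For the other inequality, by Lemma~\ref{l.exchange} it suffices to show
\begin{equation}\label{e.key}
2p(S)+2p(Sabcd)\leq p(Sab)+p(Sad)+p(Scd)+p(Sbc).
\end{equation}
Let $h_S$ be optimal for $S$, with diagonal values $f_S$. Let $\phi$ be a counting function of $abcd$ that jumps from $0$ to $1$ at a lift of $a$. Apply Lemma~\ref{l.shift} to an optimal height function for $Sabcd$ with diagonal values $f_S+\phi$. The difference $g=\tilde h-h_S$ satisfies
\[
g\circ\iota^2=g+4,\qquad g(s,s)=\phi(s),\qquad g(s,s+1)=\phi(s)+1.
\]
Let $\psi_1$ take the values $0,1,2,2$ at $0,1,2,3$ and satisfy $\psi_1(m+4)=\psi_1(m)+2$. Put $\psi_2(m)=m-\psi_1(m)$ and $h_i=h_S+\psi_i(g)$. Then $h_i\circ\iota^2=h_i+2n$, and by Lemma~\ref{l.mix} the left hand side of \eqref{e.key} is at most $\Phi(h_1)+\Phi(h_2)$.

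The height function $h_i^*=h_i\circ\iota-n$ has the same value as $h_i$, and $h_i^*\circ\iota-n=h_i$. On the diagonal,
\[
h_i^*=f_S+\psi_i(\phi+1)-1\ \leq\ f_S+\psi_i(\phi)=h_i.
\]
Now $\psi_1(\phi)$ counts $ab$ and $\psi_1(\phi+1)$ counts $ad$. So $\max(h_1,h_1^*)$ belongs to $Sab$ and $\min(h_1,h_1^*)$ belongs to $Sad$. Lemma~\ref{l.mix} with $\psi(m)=\max(m,0)$ and Lemma~\ref{l.height} give $\Phi(h_1)\leq p(Sab)+p(Sad)$. Likewise $\psi_2(\phi)$ counts $cd$ and $\psi_2(\phi+1)$ counts $bc$, so $\Phi(h_2)\leq p(Scd)+p(Sbc)$. This proves \eqref{e.key}.
\end{proof}

\subsection{Realizability}\label{s.real}
Let $Y$ be finite. By scaling and continuity in the weights, we may assume the weights are integers. Replace each chord by parallel copies of weight one, and pull common endpoints slightly apart without creating crossings. This does not change $p$ on $M(Y)$. Enlarge $Y$ so that each arc between consecutive points contains at most one endpoint. Fix $o\in Y$. By Lemma~\ref{l.glue}(2) it is enough to realize $p$ on each positively oriented triple $(o,x,y)$ with $x,y$ consecutive. Let $\eta\in\{0,1\}$ be the number of chords separating $x$ from $y$.

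Put $P(i,k)=p(o^ix^{N-i-k}y^k)$, and $r^i_k=P(i,k)-P(i,k-1)$ for $1\leq k\leq N-i$. The function $p$ does not distinguish a point from a very close one. We may thus apply (T2) with $x$ doubled, or with $y$ doubled, and obtain
\[
r^i_k\geq r^{i+1}_k\geq r^i_{k+1}.
\]
These are two of the three families of hive inequalities of \cite{KT}. The top row is $r^0=(\eta,0,\dots,0,-\eta)$. The row $r^i$ has sum
\[
\sigma_i=p(o^iy^{N-i})-p(o^ix^{N-i}).
\]
Put $\delta_i=\sigma_{i-1}-\sigma_i\in\bZ$ for $1\leq i\leq N$. By (T1), $\delta_{N+1-i}=-\delta_i$.

The vector $(\delta_{i+1},r^{i+1})$ is majorized by $r^i$. Indeed they have the same sum, and by interlacing both $\sum_{l\leq k}r_l^{i+1}$ and
\[
\delta_{i+1}+\sum_{l<k}r^{i+1}_l=\sigma_i-\sum_{l\geq k}r^{i+1}_l
\]
are at most $\sum_{l\leq k}r^i_l$. So each vector in the list
\[
r^0,\quad(\delta_1,r^1),\quad(\delta_1,\delta_2,r^2),\quad\dots,\quad\delta
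\]
majorizes the next. An integer vector majorized by $r^0$ is zero or a permutation of $r^0$. If $\eta=1$ then $\sigma_n=\pm1$, by the last assertion of Proposition~\ref{p.diagram}, so $\delta\neq0$. In either case $\delta$ is a permutation of $r^0$, and hence all vectors in the list are permutations of one another. Therefore $r^i$ is the decreasing rearrangement of $(\delta_{i+1},\dots,\delta_N)$, that is,
\begin{equation}\label{e.hive}
P(i,k)-P(i,0)=\max\Big\{\sum_{l\in A}\delta_l:\ A\subset\{i+1,\dots,N\},\ |A|=k\Big\}.
\end{equation}

Fix $u\in U^+$ and let $a_T=\diag(e^{T\delta_1},\dots,e^{T\delta_N})$, a symplectic matrix. The triple $(E_\infty,E_0,ua_TuE_0)$ is positive, since $ua_Tua_T^{-1}\in U^+$. With the obvious decorations, $\Delta(o^ix^{N-i-k}y^k)$ is the minor of $ua_Tu$ on the rows $i+1,\dots,i+k$ and the last $k$ columns. By the Cauchy--Binet formula it is a combination, with fixed positive coefficients, of the numbers $\exp(T\sum_{l\in A}\delta_l)$ for the sets $A$ in \eqref{e.hive}. As $P(i,0)$ is a gauge at $o$, this triple realizes $p$. The proof of Proposition~\ref{p.diagram} is complete.\qed

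\section{The tropical configuration of a current}\label{s.current}

We now prove Theorem~\ref{t.config}. Fix an $(n+1)$-crossing free current $\mu$. We first treat compactly supported parts of $\mu$, then pass to a limit, and finally recover the $\Gamma$-invariance lost in the truncation.

\subsection{Compactly supported measures}
Let $\nu\leq\mu$ be a flip-invariant positive measure with compact support. A finite set $Y\subset\deH$ cuts the circle into arcs $[y,y')$. Pick an interior point of each. Join the points in distinct arcs $J,J'$ by a chord of weight $\frac12\nu(J\times J')$, if this number is positive. The resulting diagram $D(\nu,Y)$ has no $n+1$ pairwise crossing chords, since these would give pairwise crossing geodesics in $\supp\mu$.

If $Y\subset Y'$, a chain of $D(\nu,Y')$ between points of $Y$ collapses to a chain of $D(\nu,Y)$, and the weight of a union of chains can only increase. So $p_{D(\nu,Y')}\leq p_{D(\nu,Y)}$ on $M(Y)$, and
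\[
p_\nu=\lim_Yp_{D(\nu,Y)}
\]
exists. By Proposition~\ref{p.diagram} it is a realizable tropical configuration on $\deH$ with $p_\nu(x^ny^n)=\frac12\nu([x,y)\times[y,x))$. It follows that
\begin{equation}\label{e.cr}
b_n^{p_\nu}([d,a],[b,c])=\nu([d,a)\times[b,c)).
\end{equation}
Clearly $p_{\g_*\nu}(\g I)=p_\nu(I)$ for $\g\in\Gamma$. Let $\mathcal G(Y)$ be the set of geodesics whose endpoints lie in different arcs $[y,y')$ of $Y$.

\begin{lem}\label{l.local}
Let $\bx$ be a tuple with underlying set $Y$.
\begin{enumerate}
\item On $M(Y)$, the function $p_\nu$ depends only on the restriction of $\nu$ to $\mathcal G(Y)$.
\item The norm of $p_\nu[\bx]$ is bounded independently of $\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
Chains between points of $Y$ use only chords that separate points of $Y$. This gives (1).

For (2), choose disjoint arcs $J_i$, closed on the left and open on the right, with $x_i$ in the interior of $J_i$. The set $\mathcal G(Y)\smallsetminus\bigcup J_i\times J_i$ is relatively compact, and discarding it changes $p_\nu$ by at most its $\mu$-measure. It thus suffices to show that $p_\nu$ is a gauge on $M(Y)$ if $\nu$ is carried by $\bigcup J_i\times J_i$.

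In every sufficiently fine diagram, a chain from $x_i$ to $x_l\neq x_i$ is then an arbitrary union of a nested family of chords around $x_i$ in $J_i$ and one around $x_l$ in $J_l$. In a splitting of $I$, at most $\min(I(x_i),N-I(x_i))$ pairs have exactly one end at $x_i$. Equality holds for all $i$ at once if we list $I$ in cyclic order and pair elements that are $n$ places apart. So the optimum is a sum over $i$ of functions of $\min(I(x_i),N-I(x_i))$ that vanish at $0$, and this is a gauge.
\end{proof}

\subsection{Construction of the configuration}
Let $\mu_j$ be the restrictions of $\mu$ to an increasing sequence of flip-invariant compact sets whose interiors cover $(\deH)^{(2)}$. Fix a non-principal ultrafilter $\omega$. By Lemma~\ref{l.local}(2), the limits $q[\bx]=\lim_\omega p_{\mu_j}[\bx]$ define a realizable tropical configuration $q$.

Given $\bx=(x_1,\dots,x_m)$, choose closed arcs $K_i\not\ni x_i$ whose interiors contain all $x_l$ with $l\neq i$. Let $J_i$ be a closed arc lying strictly to the left of $x_i$. If the $J_i$ are close enough to the $x_i$, then $J_i\cap K_i=\varnothing$, and $J_i$ lies in the interior of $K_l$ for $l\neq i$. For $y_0$ slightly to the left of $x_i$, the function $y\mapsto\beta_q([y_0,y],K_i)$ is nondecreasing and bounded on $(y_0,x_i)$. Hence
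\begin{equation}\label{e.small}
\sum_i\beta_q(J_i,K_i)\longrightarrow0\qquad\text{as each $J_i$ tends to $x_i$.}
\end{equation}
Applying Lemma~\ref{l.move} to one entry at a time, we see that
\[
p[\bx]:=\lim q[\by]
\]
exists, where each $y_i\neq x_i$ tends to $x_i$ from the left. This defines a realizable tropical configuration $p$, which is left continuous by construction. The quantity $\mu([d,a)\times[b,c))$ is left continuous in $(a,b,c,d)$ by dominated convergence. By \eqref{e.cr} it is therefore the Lagrangian crossratio of both $q$ and $p$.

\subsection{Invariance}
An element of $\Gamma$ carries an exhaustion by compact sets to another one. So the following lemma finishes the proof of Theorem~\ref{t.config}.

\begin{lem}
The classes $p[\bx]$ do not depend on the exhaustion.
\end{lem}

\begin{proof}
Let $\mu_j'$, $q'$ and $p'$ come from a second exhaustion. With $J_i,K_i$ as above, let $z_i$ be the left endpoint of $J_i$, and $y_i$ a point of its interior $\mathring J_i$. Put $B=\bigcup\mathring J_i\times\mathring J_i$. Let $\nu_j$ be equal to $\mu_j'$ on $B$ and to $\mu_j$ elsewhere.

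The set $\mathcal G(\{y_1,\dots,y_m\})\smallsetminus B$ is relatively compact. So $p_{\nu_j}[\by]=p_{\mu'_j}[\by]$ for large $j$, by Lemma~\ref{l.local}(1). On the other hand, let $Y$ be the set of endpoints of all $J_i$ and $K_i$. Then $B$ misses $\mathcal G(Y)$, so $p_{\nu_j}=p_{\mu_j}$ on $M(Y)$. Lemma~\ref{l.move} gives
\[
\|p_{\mu_j'}[\by]-p_{\mu_j}[\bz]\|=\|p_{\nu_j}[\by]-p_{\nu_j}[\bz]\|\leq\sum_i\beta_{p_{\nu_j}}(J_i,K_i)=\sum_i\beta_{p_{\mu_j}}(J_i,K_i).
\]
In the limit, $\|q'[\by]-q[\bz]\|\leq\sum_i\beta_q(J_i,K_i)$. Letting $J_i$ tend to $x_i$ and using \eqref{e.small}, we obtain $p'[\bx]=p[\bx]$.
\end{proof}

\section{Equivariant realizations}\label{s.equiv}

This section contains the proof of Theorem~\ref{t.lift}. Surfaces with cusps are handled by an ideal triangulation, and compact surfaces by cutting along one closed geodesic.

It suffices to construct $F_T$ on a non-empty $\Gamma$-invariant set $X$, which is automatically dense. Indeed, let $F\colon X\to\Fl$ be positive and equivariant. Normalize $F(o)=E_\infty$ for some $o\in X$, and write $F(y)=u(y)E_0$ with $u(y)$ unipotent upper triangular. In the linear order on $X\smallsetminus\{o\}$, the increments $u(y)^{-1}u(y')$ with $y<y'$ lie in $U^+$, so their entries increase with $y'$. Hence one-sided limits of $F$ exist. Taking the left limit at points outside $X$ gives an equivariant extension. It is positive by (P2), because any two points have two points of $X$ between them.

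\subsection{Ideal triangulations}\label{s.tri}
Let $\Gamma'<\Gamma$ preserve a tiling of an open convex subset of $\HH$ by ideal triangles, whose dual graph is a tree. Let $V\subset\deH$ be its vertex set. Being torsion-free, $\Gamma'$ acts freely on triangles and on edges.

For each triangle $\tau$ choose a realization $F_T^\tau$ of $p$ on its vertices. Since $p$ is invariant, we can arrange that $F_T^{\g\tau}\circ\g=F_T^\tau$ for $\g\in\Gamma'$. For adjacent triangles, Lemma~\ref{l.glue}(2) gives $g_T^{\tau\tau'}$ such that $F^\tau_T$ and $g_T^{\tau\tau'}F_T^{\tau'}$ together realize $p$. We make this choice once for each orbit of edges, and put $g_T^{\tau'\tau}=(g_T^{\tau\tau'})^{-1}$.

Fix a triangle $\tau_0$. For a path $\tau_0,\dots,\tau_m=\tau$ in the dual tree put $g_T^\tau=g_T^{\tau_0\tau_1}\cdots g_T^{\tau_{m-1}\tau_m}$. Then $\rho_T(\g)=g_T^{\g\tau_0}$ is a representation of $\Gamma'$, and the maps $g_T^\tau F_T^\tau$ fit together to an equivariant map $F_T\colon V\to\Fl$. Adding one triangle at a time, Lemma~\ref{l.glue}(1) shows that $F_T$ realizes $p$.

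If $\Sigma$ has cusps, we apply this to the lift of an ideal triangulation of $\Sigma$, and Theorem~\ref{t.lift} follows.

\subsection{The holonomy of a closed leaf}
Now let $\Sigma$ be compact. Cut it along a separating simple closed geodesic, so that $\Gamma=\Gamma_1*_{\langle\g\rangle}\Gamma_2$. Let $\g_+$ and $\g_-$ be the attracting and repelling points of $\g$. Put
\[
V_i=\Gamma_i\g_+,\qquad W_i=\Gamma_i\{\g_-,\g_+\},
\]
with indices chosen so that $W_1\subset[\g_-,\g_+]$ and $W_2\subset[\g_+,\g_-]$. Each half of $\Sigma$ has an ideal triangulation spiralling to its boundary whose lift has vertex set $V_i$. So \S\ref{s.tri} gives representations $\rho_T^i$ of $\Gamma_i$ and equivariant realizations $F^i_T$ on $V_i$.

By invariance, $p(I)-p(\g I)$ is a gauge $\sum g_x(I(x))$. Put $\Lambda=g_{\g_+}$. Evaluating on $\g_+^k\g_-^{N-k}$ gives $g_{\g_-}=-\Lambda$. For $y\in(\g_-,\g_+)$ and $S=\g_+^{k-1}\g_-^{N-k-1}$, put $y'=\g y$. Then (T2) gives
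\[
p(S\g_+y)-p(S\g_+y')\geq p(S\g_-y)-p(S\g_-y'),
\]
which reads $\Lambda(k)-\Lambda(k+1)\geq\Lambda(k-1)-\Lambda(k)$. Thus $\Lambda$ is concave. Define positive numbers $a_1,\dots,a_N$, depending on $T$, by
\[
\ln(a_1\cdots a_k)=T\Lambda(k)+k(N-k).
\]
Then $a_ka_{N+1-k}=1$ and $a_k/a_{k+1}\geq e^2>2$.

\begin{lem}\label{l.hol}
The gluing maps can be chosen so that, up to a global sign, $\rho_T^i(\g)$ has the eigenvalues $a_1,\dots,a_N$, in this order, on the flag $F_T^i(\g_+)$.
\end{lem}

\begin{proof}
We omit the index $i$. For a symplectic $s$ fixing $E\in\Fl$ put $\chi_E(s)(k)=\ln|\det s|_{E^k}|$. Decorate the flags on a triple containing $\g_+$ and on its image under $\g$, so that $P_T\to p$ there. Comparing the decorations transported by $\rho_T(\g)$ with the chosen ones shows that $P_T(I)-P_T(\g I)$ is a gauge on the triple, with term $T^{-1}\chi_{F_T(\g_+)}(\rho_T(\g))$ at $\g_+$. By \eqref{e.gauge},
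\[
\chi_{F_T(\g_+)}(\rho_T(\g))=T\Lambda+o(T).
\]

Take an edge $xy$ between triangles $\tau,\tau'$. Along its whole orbit replace $g_T^{\tau\tau'}$ by $s_Tg_T^{\tau\tau'}$, as allowed by Lemma~\ref{l.glue}(2). Put $E=F_T^\tau(x)$ and $E'=F_T^\tau(y)$. Since $s_T$ is symplectic, $\chi_{E'}(s_T)=-\chi_E(s_T)$. We may assume that $\g_+$ is a vertex of $\tau_0$. The path from $\tau_0$ to $\g\tau_0$ turns around $\g_+$ and crosses exactly two translates of our edge. On one of them $\g_+$ corresponds to $x$, on the other to $y$, and they are crossed in opposite directions. So $\chi_{F_T(\g_+)}(\rho_T(\g))$ changes by
\[
\pm(\chi_E(s_T)-\chi_{E'}(s_T))=\pm2\chi_E(s_T).
\]
A choice of $s_T$ with eigenvalues $e^{o(T)}$ therefore gives the required moduli.

For the signs, take $y\in V\smallsetminus\{\g_+\}$ and bring the flags at $(\g_+,y,\g y,\g^2y)$ to the form \eqref{e.normal}. Then $\rho_T(\g)=u_1d$ with $d$ diagonal, and $u_2=du_1d^{-1}$. The superdiagonal entries show that all entries of $d$ have the same sign.
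\end{proof}

\subsection{The second endpoint of the leaf}
Define $F_T^i(\g_-)$ to be the repelling flag of $\rho^i_T(\g)$, and extend $F_T^i$ equivariantly to $W_i$.

\begin{lem}\label{l.second}
The maps $F^i_T$ are positive and realize $p$ on $W_i$.
\end{lem}

\begin{proof}
We again omit $i$. For $y\in V\smallsetminus\{\g_+\}$ put $y_j=\g^{-j}y$. Then $F_T(y_j)\to F_T(\g_-)$, since $F_T(y)$ is transverse to $F_T(\g_+)$. Given a finite tuple in $W$, send to $E_\infty$ the flag at a point of $V$ that is not an endpoint of any of the boundary axes involved. The increments between consecutive entries are limits of elements of $U^+$. Two consecutive entries either have two points of $V$ between them, or are the endpoints of a boundary axis and then have transverse flags. In both cases the increment is in $U^+$ by (P2). This proves positivity.

Let $J_j$ be the closed arc between $\g_-$ and $y_j$, and $K$ the closed arc between $y$ and $\g_+$, both taken on the side of the axis that contains $W$. We claim that
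\begin{equation}\label{e.tails}
\lim_{j\to\infty}\beta_p(J_j,K)=0,\qquad\beta_{P_T}(J_j,K)\leq\frac{Nn^2\ln2}{T}\quad\text{for }j\geq n^2.
\end{equation}
For $i=2$ the points $y_j$ tend to $\g_-$ from the left, and the first statement follows from left continuity. For $i=1$ it follows from left continuity at $\g_+$, because $\beta_p(J_j,K)=\beta_p([\g_-,y],[\g^jy,\g_+])$.

For the second statement we use total positivity, which does not depend on the orientation. Normalize so that $F_T(\g_+)=E_\infty$, $F_T(\g_-)=E_0$, $\rho_T(\g)=\pm a$ with $a=\diag(a_1,\dots,a_N)$, and $F_T(y)=uE_0$ with $u\in U_{>0}$. Then $u=(a^{-1}ua)t$ with $t\in U_{>0}$. With $t_l=a^{-l}ta^l$ and $u_j=t_{j-1}\cdots t_0$ we get $u=(a^{-j}ua^j)u_j$, so $u_j\to u$. If $m$ denotes the upper right corner minor of size $N-k$, then
\[
T\,b_k^{P_T}(J_j,K)=\ln\frac{m(u)}{m(u_j)}.
\]
By the Cauchy--Binet formula,
\[
m(u_j)=\sum\ \prod_{l=0}^{j-1}\det(t_{A_{l+1},A_l})\Big(\frac{a_{A_l}}{a_{A_{l+1}}}\Big)^{l},\qquad a_A:=\prod_{s\in A}a_s.
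\]
The sum runs over the termwise increasing sequences of index sets $A_j\leq\dots\leq A_0$ from $\{1,\dots,N-k\}$ to $\{k+1,\dots,N\}$. A step with $A_{l+1}=A_l$ contributes the factor $1$. There are $r\leq k(N-k)\leq n^2$ other steps, and for each of them $a_{A_l}/a_{A_{l+1}}\leq\frac12$.

Group the terms by the sequence of distinct sets visited. If $j\geq n^2$, each group contains the term whose nontrivial steps occur at $l=0,\dots,r-1$. Summing geometric series, the whole group is at most $2^r$ times this term, however large $j$ is. Hence $m(u)\leq2^{n^2}m(u_j)$ for $j\geq n^2$, which proves \eqref{e.tails}.

Now let $\bx$ be a tuple in $W$, and let $h_1\g_-,\dots,h_r\g_-$, with $h_l\in\Gamma_i$, be its entries outside $V$. Choose $y$ so close to $\g_-$ that each $h_lK$ contains all entries other than $h_l\g_-$, and contains those outside $V$ in its interior. Let $\bx^j$ be the tuple in $V$ obtained by replacing each $h_l\g_-$ by $h_ly_j$. For large $j$, Lemma~\ref{l.move}, invariance and \eqref{e.tails} give
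\[
\|P_T[\bx]-p[\bx]\|\leq\|P_T[\bx^j]-p[\bx^j]\|+\frac{rNn^2\ln2}{T}+r\beta_p(J_j,K).
\]
Let $T\to\infty$ and then $j\to\infty$.
\end{proof}

\subsection{Closing the surface}
Apply Lemma~\ref{l.glue}(2) to $W_1$ and $W_2$. After conjugating $\rho_T^2$, the maps $F_T^1$ and $F^2_T$ agree at $\g_\pm$ and together realize $p$. The elements $\rho_T^1(\g)$ and $\rho^2_T(\g)$ now fix the same two transverse flags, so by Lemma~\ref{l.hol} they are equal in $\PSp(2n,\bR)$. We obtain a representation $\rho_T$ of $\Gamma$, and an equivariant map $F_T$ on $X=\Gamma\{\g_-,\g_+\}$ extending $F_T^1$ and $F_T^2$.

The set $X$ is the union of the translates of $W_1$ and $W_2$. These are attached to one another along translates of $\{\g_-,\g_+\}$ in the pattern of the Bass--Serre tree. By equivariance, $F_T$ realizes $p$ on the union of any two adjacent pieces. Adding one piece at a time, Lemma~\ref{l.glue}(1) shows that it realizes $p$ on $X$. This proves Theorem~\ref{t.lift}.\qed

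\section{Applications to maximal framed representations}\label{s.appl}

We can now prove the results on maximal framed representations stated in the introduction.

\subsection{The current $\mu_\rho$}
We recall its definition from \cite[Proposition~4.3, \S\S6.4, 6.5 and 7.1]{BIPP}. The Lagrangians transverse to a fixed one, denoted $\infty$, are identified with symmetric $n\times n$ matrices. The tuple $(\infty,X_1,\dots,X_m)$ is maximal exactly when all $X_{i+1}-X_i$ are positive definite. The expression
\[
\mathrm{cr}(X_1,X_2,X_3,X_4)=\frac{\det(X_1-X_3)\det(X_2-X_4)}{\det(X_1-X_2)\det(X_3-X_4)}
\]
extends to a symplectic invariant of quadruples of pairwise transverse Lagrangians. If $\varphi$ is the framing of $\rho$, put
\[
[a,b,c,d]_\rho=-v\big(\mathrm{cr}(\varphi(a),\varphi(b),\varphi(c),\varphi(d))\big).
\]
Then $\mu_\rho$ is the unique Radon measure such that
\begin{equation}\label{e.sandwich}
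\mu_\rho((d,a)\times(b,c))\leq[a,b,c,d]_\rho\leq\mu_\rho([d,a]\times[b,c])
\end{equation}
for all positively oriented $(a,b,c,d)$ in $H_\Gamma$. Existence and uniqueness hold with any non-empty invariant set in place of $H_\Gamma$. So if the framing extends to $\deH$, then \eqref{e.sandwich} holds there too.

\subsection{Crossing rectangles and Theorem~\ref{t.bound}}
\begin{prop}\label{p.bound}
Let $\bF$ be real closed, $r=n+1$, and let $(\ell_0,\dots,\ell_r,m_0,\dots,m_r)$ be a maximal tuple of Lagrangians in $\bF^{2n}$. Then one of the numbers $c_i=\mathrm{cr}(\ell_i,m_{i-1},m_i,\ell_{i-1})$, $1\leq i\leq r$, is at most $(2r)^{2n}$.
\end{prop}

\begin{proof}
Choose a chart with $\infty$ between $m_r$ and $\ell_0$, and $0$ between $\ell_r$ and $m_0$. Then $\ell_i=-B_i$ and $m_i=A_i$, where $A_0\leq\dots\leq A_r$ and $B_0\geq\dots\geq B_r$ are positive definite. We view these matrices as quadratic forms. With $C_i=A_i+B_i$ and $Q_i=A_{i-1}+B_i$,
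\[
c_i=\frac{\det C_i\,\det C_{i-1}}{\det Q_i\,\det(A_i+B_{i-1})}.
\]
The parallel sum $H_i=(C_i^{-1}+C_{i-1}^{-1})^{-1}$ satisfies
\[
H_i(\xi)=\min_{\xi'+\xi''=\xi}\big(C_i(\xi')+C_{i-1}(\xi'')\big),\qquad\det H_i=\frac{\det C_i\,\det C_{i-1}}{\det(C_i+C_{i-1})},
\]
as one sees by simultaneous diagonalization. Since $C_i+C_{i-1}\leq2(A_i+B_{i-1})$, we have $\det H_i\geq2^{-n}c_i\det Q_i$. Hence there is $\xi_i\in\bF^n$ with $Q_i(\xi_i)=1$ and $H_i(\xi_i)\geq c_i^{1/n}/2$.

The $n+1$ vectors $\xi_i$ are linearly dependent. Dividing a relation by a coefficient of largest absolute value, we find $i$ with
\[
\xi_i=\xi'+\xi'',\qquad\xi'=\sum_{k>i}t_k\xi_k,\qquad\xi''=\sum_{k<i}t_k\xi_k,\qquad|t_k|\leq1.
\]
We have $A_i\leq Q_k$ for $k>i$, and $B_{i-1}\leq Q_k$ for $k<i$. The triangle inequality gives $A_i(\xi')\leq(r-i)^2$ and $B_{i-1}(\xi'')\leq(i-1)^2$. Writing $\xi'=\xi_i-\xi''$ and $\xi''=\xi_i-\xi'$, it then gives $B_i(\xi')\leq i^2$ and $A_{i-1}(\xi'')\leq(r-i+1)^2$. The four bounds add up to at most $2r^2$. So $H_i(\xi_i)\leq2r^2$, and $c_i\leq(4r^2)^n$.
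\end{proof}

To deduce Theorem~\ref{t.bound}, choose a positively oriented tuple $(x_0,\dots,x_r,y_0,\dots,y_r)$ in $H_\Gamma$ with $J_i\subset(x_{i-1},x_i)$ and $J_{i+r}\subset(y_{i-1},y_i)$. Apply Proposition~\ref{p.bound} to its image under the framing, and use \eqref{e.sandwich}.\qed

\subsection{The characterization and Theorem~\ref{t.main}}
Suppose that $\supp\mu$ contains $n+1$ pairwise crossing geodesics. Small closed arcs around their endpoints satisfy $\mu(\mathring J_i\times\mathring J_{i+n+1})>0$ for all $i\leq n+1$. By Theorem~\ref{t.bound} this excludes (2). It also excludes (3), which would force $\mu_{\rho_j}(J_i\times J_{i+n+1})\to\infty$ for every $i$.

\medskip
\emph{(1) implies (3).} Take $p$ from Theorem~\ref{t.config}, and $\rho_T$, $F_T$ and the dense set $X$ from Theorem~\ref{t.lift}. The Lagrangian part of $F_T$ is a maximal framing defined on $\deH$. For compact $\Sigma$, the existence of the positive equivariant map $F_T$ makes $\rho_T$ Hitchin \cite[Theorem~1.15]{FG}. For positively oriented quadruples in $X$,
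\[
T^{-1}[a,b,c,d]_{\rho_T}=b_n^{P_T}([d,a],[b,c])\longrightarrow\mu([d,a)\times[b,c)).
\]
Let $R$ be any product of two disjoint closed arcs. Approximate it from inside and from outside by rectangles with vertices in $X$, and use \eqref{e.sandwich}. We get
\begin{equation}\label{e.port}
\mu(\mathring R)\leq\liminf T^{-1}\mu_{\rho_T}(\mathring R)\leq\limsup T^{-1}\mu_{\rho_T}(R)\leq\mu(R).
\end{equation}
So $\mu_{\rho_T}/T$ converges to $\mu$ on all rectangles with $\mu$-null boundary, and hence in the weak-$*$ topology.

\medskip
\emph{(1) implies (2).} We take an ultralimit of the same representations, as in \cite{BP}, with $T$ running through the positive integers. Call a sequence of numbers or matrices \emph{moderate} if it is $O(e^{CT})$ for some $C$, and put $v(x)=-\lim_\omega T^{-1}\ln|x_T|$. The moderate real sequences, modulo those with $v=\infty$, form a Robinson field $\bF$. It is real closed, and $v$ is a non-Archimedean order compatible valuation on it \cite[\S6.1]{BIPP}.

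Choose a positively oriented triple $(o,o',o'')$ of points with trivial stabilizers, lying in distinct $\Gamma$-orbits. Conjugate $\rho_T$ so that the framing sends them to $\infty,0,\Id$. On $\deH\smallsetminus\{o\}$ the framing is then an increasing family of symmetric matrices $M(x)=M_T(x)$. By \eqref{e.sandwich} and \eqref{e.port}, each crossratio $[a,b,c,d]_{\rho_T}$ is $O(T)$. So for $z'<x<y<z$ the quotient
\[
\frac{\det(M(z)-M(z'))}{\det(M(y)-M(x))}=\exp\big([x,y,z,o]_{\rho_T}+[o,z',x,z]_{\rho_T}\big)
\]
is moderate. Take $z'<o'$ and $z>o''$, so that $M(z)-M(z')\geq\Id$. The case $(x,y)=(o',o'')$ shows that $M(z)-M(z')$ is moderate, and hence so is every $M(x)$. The general case then shows that every $(M(y)-M(x))^{-1}$ is moderate.

Let $\g\neq1$, and let $M_0,M_1,M_2$ be the matrices at $\g o,\g o',\g o''$. Put $C=(M_0-M_1)^{-1}$ and
\[
Q=(M_0-M_2)^{-1}-C=(M_0-M_2)^{-1}(M_2-M_1)(M_0-M_1)^{-1}.
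\]
The matrix $Q$ is positive definite by maximality, and $Q^{\pm1}$ are moderate. The transformation $Z\mapsto M_0-(C+Q^{1/2}ZQ^{1/2})^{-1}$ is thus given by a moderate symplectic matrix, and it sends $(\infty,0,\Id)$ to $(M_0,M_1,M_2)$. It differs from $\rho_T(\g)$ by an element of the compact stabilizer of $(\infty,0,\Id)$. So $\rho_T(\g)$ is moderate.

Consequently $(\rho_T)$ defines a representation $\rho\colon\Gamma\to\PSp(2n,\bF)$, and $(M_T)$ defines an equivariant map on $H_\Gamma$. Its increments are positive semidefinite and invertible, so it is a maximal framing. Finally
\[
[a,b,c,d]_\rho=\lim_\omega T^{-1}[a,b,c,d]_{\rho_T}
\]
lies between $\mu((d,a)\times(b,c))$ and $\mu([d,a]\times[b,c])$, by \eqref{e.sandwich} and \eqref{e.port}. Uniqueness in \eqref{e.sandwich} gives $\mu_\rho=\mu$.\qed

\subsection{The boundary and Corollary~\ref{c.boundary}}
Let $\Sigma$ be compact. Hitchin representations are maximal \cite{BILW}, so $\partial\mathrm{Hit}_n\subset\partial\mathrm{Max}_n$. Suppose that $\mu_{\rho_j}/T_j\to\mu\neq0$, with $\rho_j$ maximal and $T_j>0$. By \eqref{e.length} and continuity of the intersection \cite{Bo},
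\[
L(\rho_j(\g))/T_j\longrightarrow i(\mu,\delta_c).
\]
The limit is nonzero for some $c$, since every geodesic is crossed by an axis. So if $T_j\to\infty$, the $\rho_j$ leave every compact set. Conversely, if $T_j$ is bounded along a subsequence, then so are the eigenvalues of each $\rho_j(\g)$. That subsequence stays in a compact subset of the character variety, by properness of the marked length spectrum \cite{Pa}. The equalities in Corollary~\ref{c.boundary} now follow from the equivalence of (1) and (3) in Theorem~\ref{t.main}. The remaining assertions are proved in \S\ref{s.multi}.

\section{Examples of crossing free currents}\label{s.examples}

We end with three families of examples on a compact surface $\Sigma$.

\subsection{Multicurves}\label{s.multi}
By thinness of triangles, there is $R>0$ such that the closed $R$-neighbourhoods of any three pairwise crossing geodesics have a common point. These neighbourhoods are convex. By Helly's theorem, every finite pairwise crossing family therefore meets a single ball of radius $R$. Only boundedly many lifts of a given finite union of closed geodesics meet such a ball. So every weighted multicurve is $(n+1)$-crossing free for large $n$, and the least $n$ for which it lies in $\partial\mathrm{Max}_n$ is the largest number of its lifts that cross pairwise. This complements \cite[Theorem~1.4]{BIPP}, which gives a sufficient condition for $\mu_\rho$ to be a multicurve. As weighted multicurves are dense among currents \cite{Bo}, the union of the $\partial\mathrm{Max}_n$ is dense.

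In an embedded one-holed torus take $n+1$ simple closed curves of distinct slopes, drawn as straight lines through one point. They are pairwise in minimal position, so their lifts through a common point have pairwise linked endpoints. Two lifts of the same simple curve never cross. The sum of these curves thus lies in $\partial\mathrm{Max}_{n+1}\smallsetminus\partial\mathrm{Max}_n$. This completes the proof of Corollary~\ref{c.boundary}.

\subsection{The figure eight}
Let $c$ be a closed geodesic with one double point in an embedded pair of pants. No component of $\Sigma\smallsetminus c$ is a disc, so no three lifts of $c$ bound a triangle, and $\delta_c$ is $3$-crossing free. The intersection number with $c$ is therefore the length function of a maximal framed representation into $\PSp(4,\bF)$. Since $\delta_c$ is not a sum of measured laminations, it cannot be obtained from a direct sum of non-Archimedean maximal framed representations into $\mathrm{SL}(2,\bF)$.

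\subsection{Multi-foliations}
Pozzetti and Shi attach a current to each direction on a $1/m$-translation surface. For $m=2n$ the set of directions involved is symmetric, so the current is unoriented, and it is $(n+1)$-crossing free by \cite[Theorem~1.3]{PS}. All these currents are thus projective limits of the currents of Hitchin representations into $\PSp(2n,\bR)$.

\end{document}
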